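\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\N{\mathcal N}\def\HH{\mathcal H}\def\F{\mathcal F}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\begin{document}
\title[Logarithmic Hausdorff measure]{On the logarithmic Hausdorff measure of the spectrum of the critical almost Mathieu operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Hausdorff measure of the spectrum of the critical almost Mathieu operator, up to a constant factor, for every irrational frequency and every gauge function of logarithmic type. The answer is an explicit recursion in the denominators of the convergents. For exponentially well approximated frequencies, the measure vanishes already for the gauge $(\log\frac1s)^{-1}(\log\log\frac1s)^{-3}$, and the exponent $3$ is optimal. We also show that the logarithmic dimension of the spectrum takes every value in $[1,\infty)$.
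\end{abstract}
\maketitle

\section{Introduction}

We study the size of the spectrum of the almost Mathieu operator at critical coupling,
\[
(H_{\alpha,\theta}\psi)(n)=\psi(n+1)+\psi(n-1)+2\cos(2\pi\alpha n+\theta)\psi(n),\qquad \psi\in\ell^2(\Z).
\]
For irrational $\alpha\in(0,1)$ the spectrum $S=S(\alpha)\subset[-4,4]$ is independent of $\theta$ and has zero Lebesgue measure \cite{La,AK}. How thin it is depends on the denominators $1=q_0\le q_1<q_2<\cdots$ of the convergents $p_n/q_n$ of $\alpha$. Avila, Last, Shamis and Zhou \cite{ALSZ} found that if
\[
\beta(\alpha)=\limsup_{n\to\infty}\frac{\log q_{n+1}}{q_n}
\]
is positive, then $S(\alpha)$ has to be measured on a logarithmic scale. Here we determine its size on that scale for all $\alpha$.

\subsection{Hausdorff measure of the spectrum}
For a gauge function $\omega$, let $\HH^\omega_\epsilon(K)$ be the infimum of $\sum\omega(|J_i|)$ over covers of $K$ by open intervals of length at most $\epsilon$, and let $\HH^\omega=\lim_{\epsilon\to0}\HH^\omega_\epsilon$. Put $f(\ell)=\omega(e^{-\ell})$ and $f(\infty)=0$. We call $\omega$ \emph{logarithmic} if, on $[1,\infty)$, the function $f$ is positive and continuous,
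\begin{equation}\label{gauge}
\ell f(\ell)\ \text{is non-increasing},\qquad\text{and}\qquad f(\ell)\le Df(2\ell)\ \text{for some constant }D.
\end{equation}
We take $\omega$ constant on $[1/e,\infty)$. Examples are
\[
\omega_t(s)=\frac1{\log^t\frac1s}\quad(t\ge1),\qquad
\widehat\omega_t(s)=\frac{1}{\log\frac1s\,\log^t(e\log\frac1s)}\quad(t\ge0).
\]

By \cite{CS}, one always has $\HH^{\omega_1}(S)>0$. Theorem 1 of \cite{ALSZ} states that $\HH^{\omega_t}(S)=0$ if $\beta(\alpha)>0$ and $t>2$. It also states that for each $\omega=o(\omega_1)$ one has $\HH^\omega(S)=0$ on a dense $G_\delta$ set of frequencies.

To state our result, put
\[
b_n=\frac{q_{n+1}}{q_n},\qquad \varphi(u)=\frac{u}{\log(e/u)},\qquad g_n(u)=q_{n+1}f\big(1+b_n\varphi(u)\big)\quad(0\le u\le1),
\]
and for $v\in[0,\infty]$ let
\begin{equation}\label{Phi}
\Phi_n(v)=\min_{0\le\delta\le1}\Big\{q_nf\Big(\log\frac{eq_n}{\delta}\Big)+\int_\delta^1\min\{v,g_n(u)\}\,du\Big\}.
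\end{equation}
The maps $\Phi_n$ are continuous and non-decreasing, and $\Phi_n(v)\le v$. Hence the limits
\[
v_n=\lim_{m\to\infty}\Phi_n\circ\dots\circ\Phi_m(\infty),\qquad V(\alpha,\omega)=\lim_{n\to\infty}v_n\in[0,\infty]
\]
exist, and $v_n=\Phi_n(v_{n+1})\le v_{n+1}$.

\begin{theorem}\label{T1}
For every irrational $\alpha\in(0,1)$ and every logarithmic gauge $\omega$,
\[
C^{-1}V(\alpha,\omega)\le\HH^\omega(S(\alpha))\le C\,V(\alpha,\omega),
\]
where $C$ depends only on $D$.
\end{theorem}

In particular, the frequencies for which the measure vanishes are exactly those with $V(\alpha,\omega)=0$. Under the hypothesis of \cite{ALSZ} we obtain the following sharp statement.

\begin{theorem}\label{T2}\
\begin{enumerate}
\item If $\beta(\alpha)>0$, then $\HH^{\widehat\omega_3}(S(\alpha))=0$. In particular, $\HH^{\omega_t}(S(\alpha))=0$ for all $t>1$.
\item If $cq_n\le\log q_{n+1}\le q_n^{1+o(1)}$ for some $c>0$ and all large $n$, then $\HH^{\widehat\omega_t}(S(\alpha))=\infty$ for all $t<3$.
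\end{enumerate}
\end{theorem}

The frequencies in (2) realize every value of $\beta(\alpha)$ in $(0,\infty]$.

Most earlier work concerns the gauges $s^t$, which are not covered by \eqref{gauge}. Last and Shamis \cite{LS} gave the first frequencies for which the Hausdorff dimension is zero. Becker, Jitomirskaya and Krasovsky \cite{BJK1,BJK2} proved that the $\frac12$-dimensional measure is always finite. Positive dimension was obtained by Helffer, Liu, Qu and Zhou \cite{HLQZ} for a dense set of frequencies, and by Qu and Wang \cite{QW} for almost all. For logarithmic gauges and $\beta(\alpha)>0$, we know of no upper bound beyond \cite{ALSZ} and no lower bound for any gauge $o(\omega_1)$.

\subsection{Logarithmic dimension}
Let $\dim_{\log}S=\inf\{t\ge1:\HH^{\omega_t}(S)=0\}$. This equals $1$ for many frequencies with $\beta(\alpha)=0$, and all larger finite values occur.

\begin{theorem}\label{T3}
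Let $\Upsilon=\limsup_n(\log\log q_n)^{1/n}$.
\begin{enumerate}
\item $\dim_{\log}S(\alpha)\le\max\Big\{1,\ \liminf\limits_{n\to\infty}\dfrac{\log q_n}{\log\log q_{n+1}}\Big\}$.
\item If $1<\Upsilon\le\infty$, then $\dim_{\log}S(\alpha)\le1+\dfrac2{\Upsilon-1}$. Equality holds if $\log\log q_{n+1}/\log\log q_n\to\Upsilon$.
\end{enumerate}
\end{theorem}

\subsection{Structure of the paper, and an estimate in the gaps}
Let $\N$ be the integrated density of states and $\gamma$ the Lyapunov exponent. For $\xi\in[0,1]$ put
\[
u_n(\xi)=2\dist\big(q_n\xi,\tfrac12+\Z\big),\qquad H_n(\xi)=\frac{\varphi(u_n(\xi))}{q_n}+\frac1{q_{n+1}}.
\]
The function $H_n$ is $4$-Lipschitz and at most $2/q_n$. Let $P_n$ be the set of $\xi\in[0,1]$ such that $\xi\equiv k\alpha \bmod 1$ for some $|k|<q_n/2$. It contains $0$ and $1$ and is $\frac1{2q_n}$-separated. Our main estimate has absolute constants.

\begin{proposition}\label{main}\
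\begin{enumerate}
\item If $\N(E)\notin P_n$, then $\gamma(E)\le CH_n(\N(E))$.
\item Let $I\subset[0,1]$ be a closed interval of length $3/q_{n+1}$, and let $\xi\in I$ satisfy $q_{n+1}H_n(\xi)\ge K_0\log(2b_n)$. Then $\gamma(E)\ge cH_n(\xi)$ for some $E$ with $\N(E)\in I$.
\end{enumerate}
\end{proposition}

We do not compare $\alpha$ with $p_n/q_n$ at a fixed energy, as is done in \cite{LS,ALSZ}. Instead we renormalize exactly, using the monodromization method of Buslaev and Fedotov \cite{BF}, written in the language of commuting pairs as in \cite{AK}. The observation that entire solutions of minimal growth keep the renormalized matrices in a finite-dimensional family is due to \cite{BF}. Section~\ref{S2} gives a real version with uniform bounds and with control of the rotation number.

Section~\ref{S3} proves Proposition~\ref{main}. The special role of the band centres $u_n=0$ is familiar from the work of Helffer and Sj\"ostrand \cite{HS}. Section~\ref{S4} turns the proposition into estimates of lengths by a conformal map. The theorems are proved in Sections~\ref{S5} and~\ref{S6}. In Sections~\ref{S2}--\ref{S4} the constants $c,C>0$ are absolute unless stated otherwise.

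\section{Two auxiliary propositions}\label{S2}

Let $A:\R/\Z\to SL_2(\R)$ be a null-homotopic cocycle over an irrational rotation by $\alpha>0$, with iterates $A_q$ and Lyapunov exponent $\gamma(A)$. We identify the projective line with $\R/\Z$. A tilde denotes a continuous lift to homeomorphisms of $\R$. The \emph{displacement} $\tilde g(\phi)-\phi$ of a lifted matrix varies by less than $1$ with $\phi$. The rotation number $\rho(A)$ is the mean displacement of $\tilde A$ per iterate. If $A$ is uniformly hyperbolic, its \emph{label} $k(A)$ is the degree of its unstable direction, and $\rho(A)\equiv k(A)\alpha\bmod1$. We write
\[
u(A)=2\dist(\rho(A),\tfrac12+\Z).
\]
The almost Mathieu cocycle
\[
A_E(x)=\begin{pmatrix}E-2\cos2\pi x&-1\\1&0\end{pmatrix}
\]
is uniformly hyperbolic for $E\notin S$, and $\rho(A_E)=1-\N(E)$; see \cite{DF}. By \cite{BJ}, $\gamma=0$ on $S$.

\subsection{Normal forms}
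Let $\F$ be the set of null-homotopic $A$ whose entries are trigonometric polynomials of degree at most one and whose trace has the form
\[
\Tr A=2t,\qquad t=\eta+\cos\vartheta,\qquad \vartheta=2\pi(x-x_0).
\]
We call $x_0$ the \emph{phase}. Write $A=tI+X$ with $X=X_0+X_c\cos\vartheta+X_s\sin\vartheta$, and put $m=-\det X_s$.

\begin{lemma}\label{normal}
We have $m\ge0$. After a constant conjugation, unique up to sign and locally continuous in $A$,
\[
X=\begin{pmatrix}X_{11}&r_1\sin\vartheta-r_2\\ r_1\sin\vartheta+r_2&-X_{11}\end{pmatrix},\qquad
X_{11}=\sqrt{1+m}\cos\vartheta+\frac\eta{\sqrt{1+m}},
\]
where $r_1^2=m$ and $r_2^2=1+m-\eta^2m/(1+m)$.
\end{lemma}

\begin{proof}
The form $\langle X,X\rangle=-\det X$ on traceless matrices has signature $(2,1)$. The identity $\langle X,X\rangle=t^2-1$ gives $X_s\perp X_0,X_c$ and
\[
\langle X_c,X_c\rangle=1+m,\qquad\langle X_0,X_c\rangle=\eta,\qquad\langle X_0,X_0\rangle=\eta^2-1-m.
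\]
If $m<0$, the form is positive definite on $X_s^\perp$, so the Gram determinant $\eta^2m-(1+m)^2$ of $X_0,X_c$ is non-negative. This forces $m=-1$, $\eta=0$ and $X_0=X_c=0$, and then $A$ is not null-homotopic.

If $m=0$ and $X_s\ne0$, then $A$ is triangular in a fixed basis. Its diagonal entries are real trigonometric polynomials with product $1$, hence constant. This contradicts the form of the trace.

Now diagonalize $X_c$. The Lorentz plane $X_c^\perp$ contains the orthogonal vectors $X_s$ and $X_0-\frac\eta{1+m}X_c$. Either the first is spacelike, or it vanishes and the second is timelike. A unique boost puts them on the coordinate axes.
\end{proof}

We call $A$ \emph{reduced} if it is in this normal form and $m\le2$. Then $-A$ is also reduced. Since $\eta^2m\le9$, we have $A=\diag(2\eta,0)+O(1)$. An invariant cone for large $|\eta|$ therefore gives a constant $\eta_0\ge3$ such that, for reduced $A$ and any frequency,
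\begin{equation}\label{large}
\begin{gathered}
\gamma(A)\le\log(2|\eta|+C),\qquad |\eta|\ge\eta_0\ \Longrightarrow\ \gamma(A)\ge\log|\eta|,\\
\gamma(A)\ge\log\eta_0\ \Longrightarrow\ A\text{ is uniformly hyperbolic and }k(A)=0.
\end{gathered}
\end{equation}

\subsection{Renormalization}
For $\tau=q\alpha-p$ put $q(\tau)=q$ and $A^\tau=A_q$. Let $\sigma,\tau>0$ be a basis of $\Z+\alpha\Z$, so that $q(\tau)\sigma-q(\sigma)\tau=\pm1$. A \emph{frame} for $A\in\F$ and $(\sigma,\tau)$ is an entire map $\Psi:\C\to SL_2(\C)$, real on $\R$, such that
\[
A^\sigma(x)\Psi(x)=\pm\Psi(x+\sigma),\qquad A^\tau(x)\Psi(x)=\Psi(x+\tau)B(x/\sigma)
\]
for some $B\in\F$. We call $B$ the \emph{matrix} of the frame, and regard it as a cocycle with frequency $h=\tau/\sigma$. For all integers $k,l$,
\begin{equation}\label{conj}
A^{k\tau-l\sigma}(x)\Psi(x)=\pm\Psi(x+k\tau-l\sigma)B_k(x/\sigma).
\end{equation}
Thus frames can be composed. They can also be inverted: if $\sigma=\alpha$, then $\Psi(\alpha x)^{-1}$ is a frame for $B$ and $(1/\alpha,1)$, with matrix $\pm A$.

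There is an integer $j$ with $\tilde A^\sigma(x)\tilde\Psi(x)=\tilde\Psi(x+\sigma)+j$. This makes $\tilde B$ periodic, so the homotopy condition on $B$ is automatic. It also shows that
\begin{equation}\label{w}
w(\Psi):=\lim_{x\to+\infty}\frac{\tilde\Psi(x)(0)}x=\frac{q(\sigma)\rho(A)-j}\sigma .
\end{equation}
We have
\begin{equation}\label{transf}
\gamma(B)=\frac{\gamma(A)}\sigma,\qquad\rho(B)=q(\tau)\rho(A)-\tau w,\qquad k(B)=\sigma\,(k(A)-w).
\end{equation}
For the first identity take $l=\lfloor kh\rfloor$ in \eqref{conj}, so that $|q(k\tau-l\sigma)|\sim k/\sigma$. This also shows that $B$ is uniformly hyperbolic if $A$ is. For the second take $l=0$. The third applies to uniformly hyperbolic $A$, and holds because $\Psi$ matches the unstable directions.

\begin{proposition}\label{frames}
Fix a basis $(\sigma,\tau)$.
\begin{enumerate}
\item Any two frames for the same $A$ satisfy $|w-w'|\le1/\sigma$.
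\item Let $s\mapsto A^{(s)}\in\F$, $s\in[0,1]$, be a continuous path with constant phase. Then $[0,1]$ can be divided into finitely many closed intervals, each carrying a continuous family of frames with reduced matrices. The phases of these matrices take at most two values, which differ by $h/2$. At a common endpoint the two frames satisfy $\Psi'(x)=\Psi(x)R(x/\sigma)$ with $\|R\|_{C^1(\R)}\le C$.
\end{enumerate}
\end{proposition}

Let $\sigma_0=1$, $\sigma_{n+1}=|q_n\alpha-p_n|$ and $h_n=\sigma_{n+1}/\sigma_n$. Then $q_{n+1}<1/\sigma_{n+1}<q_{n+1}+q_n$, so $h_n\asymp1/b_n$. A frame \emph{of level $n$} is a frame for $A_E$ and $(\sigma_n,\sigma_{n+1})$.

\begin{proposition}\label{winding}
There is an absolute $C_0\ge1$ such that every frame of level $n$ satisfies $|w|\le C_0q_n$. Consequently, its matrix satisfies $u(B)=u_n(\N(E))+O(h_n)$.
\end{proposition}

\subsubsection{Proof of Proposition~\ref{frames}}
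Write $\Delta(a)=\diag(a,a^{-1})$ and $\zeta=e^{2\pi ix/\sigma}$.

\smallskip\noindent\emph{Step 1: solutions near $+i\infty$} (cf.\ \cite[Section 2]{BF}).
For large $\im x$, the matrix $e^{i\vartheta}A$ is a small perturbation of a rank one projection. The contraction principle gives two invariant directions, holomorphic in $e^{2\pi ix}$ near $0$. Thus on a half-plane $\im x\ge y_0>0$ there is a bounded, $1$-periodic, holomorphic $Z$ with $\det Z=1$ and
\[
Z(x+\alpha)^{-1}A(x)Z(x)=\Delta(e^{-i\vartheta+\varepsilon(x)}),\qquad\varepsilon(x)=O(|e^{2\pi ix}|).
\]
Here $y_0$ and the bounds depend only on $\sup_\R\|A\|$.

For $k\ge1$, let $l$ be a point of $\sigma^{-1}\Z$ nearest to $k$. The equation $\chi(x+\sigma)-\chi(x)=e^{2\pi ikx}$ has the solution
\[
\frac{e^{2\pi ikx}-e^{2\pi ilx}}{e^{2\pi ik\sigma}-1}.
\]
We omit $e^{2\pi ilx}$ if $l=0$, and use $xe^{2\pi ikx}/\sigma$ if $l=k$. The denominator has modulus at least $4\sigma|k-l|$, and $l\ge2k/3$ unless $l=0$. So this solution is at most $C\sigma^{-1}(1+|x|)e^{-\pi k\im x}$ in modulus.

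Apply this to the Fourier series of the $q(\sigma)$-th Birkhoff sum of $\varepsilon$. On $\im x\ge y_1:=2y_0+1$ we obtain a solution of $Y(x+\sigma)=A^\sigma(x)Y(x)$ of the form
\begin{equation}\label{Y}
Y=Z\,\Delta\big(\exp(-\pi iq(\sigma)x^2/\sigma+iax+\chi(x))\big).
\end{equation}
The real number $a$ depends only on $\alpha,\sigma,x_0$, and $\chi\to0$ as $\im x\to\infty$ in vertical strips.

Now $Y(x+\tau)^{-1}A^\tau(x)Y(x)=\Delta(\nu(x))$ with $\nu$ $\sigma$-periodic. Since $q(\tau)\sigma-q(\sigma)\tau=\pm1$, formula \eqref{Y} gives $\nu\sim\nu_0\zeta^{\mp1}$ as $\zeta\to0$. Here $|\nu_0|=1$, and $\nu_0$ depends on $A$ only through $x_0$. Multiplying $Y$ on the right by a quarter turn if necessary, we assume $\nu\sim\nu_0\zeta^{-1}$. For $\kappa\in\frac12\Z$ put $Y_\kappa=Y\Delta(\zeta^\kappa)$.

\smallskip\noindent\emph{Step 2: the index of a frame.}
Suppose that $\Psi$ is real and entire, $\det\Psi=1$, and $F=Y_\kappa^{-1}\Psi$ is holomorphic in $\zeta$ at $0$. Then
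\[
B(x/\sigma)=F(x+\tau)^{-1}\Delta(e^{-2\pi i\kappa h}\nu(x))F(x)
\]
has a simple pole at $\zeta=0$, and by reality also at $\infty$. Its trace is asymptotic to $e^{-2\pi i\kappa h}\nu_0\zeta^{-1}$. So $\Psi$ is a frame, and its matrix has phase $\mathrm{const}-\kappa h$. We call $\kappa$ the \emph{index} of $\Psi$.

Every frame has an index. Indeed, let $Z_B$ diagonalize $B$ as in Step 1. The matrix $Y^{-1}\Psi Z_B(x/\sigma)$ is bounded on horizontal lines, and it conjugates two diagonal cocycles that expand the first axis. It is therefore diagonal, equal to $\Delta(\zeta^\kappa e^g)$ with $g$ periodic. The difference $g(x+\tau)-g(x)$ is bounded. Since $h$ is irrational, $g$ contains no negative powers of $\zeta$.

By Liouville's theorem, frames of equal index differ by a constant matrix. The operator $T\psi(x)=A^\tau(x)^{-1}\psi(x+\tau)$ sends $\Psi$ to $\Psi B(x/\sigma)^{-1}$. This is a frame of index $\kappa+1$, with matrix $B(\cdot+h)$ and the same $w$.

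\smallskip\noindent\emph{Step 3: changing the index by $\frac12$.}
Let the matrix $B$ of $\Psi$ have $m>0$. Let $B_+=\frac12(I+X_c-iX_s)$ be the coefficient of $z=e^{i\vartheta}$ in $B$. Then $\Tr B_+\overline{B_+}=1+m$, and $\ker B_+=\C v$ is not a real line. In the basis $(\bar v,v)$,
\[
B=\begin{pmatrix}z+a_0&\bar c_0+\bar c_1z^{-1}\\ c_0+c_1z&z^{-1}+\bar a_0\end{pmatrix}.
\]
The condition $\det B=1$ gives $\bar a_0=\bar c_0c_1$ and $|a_0|^2=|c_0|^2+|c_1|^2$. Hence $(|c_0|^2-1)(|c_1|^2-1)=1$. Also $m=|c_1|^2-1$.

Let $R$ be the real matrix that equals $\Delta(z^{-1/2})$ in this basis. Then $R(x+h)^{-1}B(x)R(x)$ has first column $\big(e^{\pi ih}(z+a_0),\,e^{-\pi ih}(c_0z^{-1}+c_1)\big)$. It belongs to $\F$, with parameter $m'=|c_0|^2-1=1/m$. So $\Psi R(x/\sigma)$ is a frame. Its index is $\kappa\pm\frac12$, since $\|R\|\asymp|\zeta|^{-1/2}$ near $\zeta=0$. Its value of $w$ differs from $w(\Psi)$ by $\pm1/\sigma$.

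Conversely, suppose that frames $\Psi,\Psi'$ of indices $\kappa,\kappa+\frac12$ both exist. Then
\[
\Psi^{-1}\Psi'=F^{-1}\Delta(\zeta^{1/2})F'=R_-\zeta^{-1/2}+\overline{R_-}\zeta^{1/2},
\]
and the range of $R_-$ is $\ker\overline{B_+}$. If $m=0$, this line is real and $\Psi^{-1}\Psi'$ is singular, which is impossible. So $m>0$, and $\Psi'$ is obtained from $\Psi$ by the above construction, a power of $T$ and a constant matrix. This proves (1).

\smallskip\noindent\emph{Step 4: existence.}
The holomorphic solutions of $\psi(x+\sigma)=A^\sigma(x)\psi(x)$ are the sections of a rank two bundle over $\{\zeta\neq0,\infty\}$. Extend it to the Riemann sphere by taking the columns of $Y$ as a basis at $0$, and those of $\overline{Y(\bar x)}$ at $\infty$. Its determinant is trivial. By the Birkhoff--Grothendieck theorem it is isomorphic to $\mathcal O(d)\oplus\mathcal O(-d)$ for some $d\ge0$. If $d=0$, a suitably normalized real basis of global sections is a frame.

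Let $d\ge1$. Up to a scalar, there is one section vanishing to order $d$ at $\infty$. Multiplying it by $\zeta^{d/2}$ gives a nowhere vanishing solution $\psi$ of $\psi(x+\sigma)=(-1)^dA^\sigma(x)\psi(x)$, of order $d/2$ at both ends. By uniqueness we may take $\psi$ real. Under $T$, each component of $Y^{-1}T^k\psi$ that is not identically zero is multiplied by a factor asymptotic to a unimodular multiple of $\zeta^{\pm1}$; the sign depends only on the component.

The periodic entire function $\det(\psi,T\psi)$ is therefore bounded, hence constant. If it were zero, then $T\psi=g\psi$ with $g$ entire, periodic, zero-free and asymptotic to a multiple of $\zeta^{\pm1}$. But $g$ is real on $\R$, so its winding number is zero. Thus the constant is non-zero, and $T^2\psi+\psi=g\,T\psi$ for a real periodic entire $g$. Looking at a non-zero component, we find $|\zeta g|\to1$ as $\zeta\to0$. Hence $g=2\eta+2\cos2\pi(x/\sigma-x_0')$ for some $\eta,x_0'$. After one column is rescaled, $(T\psi,\psi)$ is a frame.

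\smallskip\noindent\emph{Step 5: paths.}
By Steps 2--4, for each $s$ there is a frame with $m\le1$ and index $\kappa\in\{0,\frac12\}$. It trivializes the bundle built as in Step 4 from $(-1)^{2\kappa}A^\sigma$ and $Y_\kappa$. This bundle depends continuously on $s$. We use the standard stability of the trivial bundle on the sphere, a consequence of $H^1(\mathbb P^1,\mathcal O)=0$ and the implicit function theorem: nearby bundles are trivial, with bases of sections that depend continuously on the parameter.

Symmetrizing these sections and applying Lemma~\ref{normal}, we get continuous frames with reduced matrices near $s$. Compactness gives the partition. At a common endpoint, frames of equal index agree up to sign. If the indices differ, then $mm'=1$, so $\frac12\le m\le2$ and $\eta$ is bounded. The transition is then a product of the matrix from Step 3, at most one factor coming from $T^{\pm1}$, and a constant matrix. Each of these ranges over a compact set. \qed

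\subsubsection{Proof of Proposition~\ref{winding}}
We first show that if $A$ is reduced and $\sigma=\alpha<1$, then
\begin{equation}\label{onestep}
|w(\Psi)|\le C/\alpha .
\end{equation}
By Proposition~\ref{frames} we may assume that $B$ is reduced and $\kappa\in\{0,\frac12\}$. If $A$ has $|\eta|\ge\eta_0$, then $\gamma(B)\ge\gamma(A)\ge\log\eta_0$. Both labels vanish by \eqref{large}, and $w=0$ by \eqref{transf}.

Otherwise $A$ is uniformly bounded, so $y_1$ is an absolute constant. Since $q(\sigma)=1$, we can take $|a|\le C/\alpha$ in \eqref{Y}. Then $\|Y_\kappa^{\pm1}\|\le e^{C/\alpha}$ for $\im x\ge y_1$ and $|x|\le10(1+y_1)$. Let $M$ be the maximum of $\|\Psi\|$ on the rectangle $[0,\alpha]+i[-y_1,y_1]$. Then
\[
\|\Psi(x)\|\le Me^{C/\alpha}\qquad\text{for }|x|\le10(1+y_1).
\]
For $|\im x|\le y_1$ this follows from $\Psi(x+\alpha)=\pm A(x)\Psi(x)$. For $\im x\ge y_1$ it follows from the maximum principle for $Y_\kappa^{-1}\Psi$ in the variable $\zeta$. The lower half-plane is symmetric.

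By Jensen's formula, an entry of $\Psi$ that reaches $M/2$ on the rectangle has at most $C/\alpha$ zeros in $[0,1]$. It therefore has at most $C$ zeros in some interval of length $\alpha$. On that interval the corresponding column turns by a bounded angle. Choose $\tilde A$ with bounded displacement. Then $|j|\le C$ in \eqref{w}, which gives \eqref{onestep}.

Composing $n$ such frames, we obtain a frame of level $n$ with $|w|\le C\sum_{l\le n}\sigma_l^{-1}\le Cq_n$. Proposition~\ref{frames}(1) extends the bound to all frames of level $n$. The last assertion follows from \eqref{transf}, since $q(\sigma_{n+1})=\pm q_n$. \qed

\section{The main estimate}\label{S3}

\subsection{Slowly varying products}
In this subsection $B$ is reduced, $|\eta|\le\eta_0$, and the frequency is $h\in(0,1)$. Put $x_*=x_0-\frac12$ if $\eta\ge0$, and $x_*=x_0$ otherwise. Let $\Gamma=\int_0^1\log\mathrm{Spr}\,B(x)\,dx$, where $\mathrm{Spr}$ is the spectral radius. Then $\Gamma=\int_{|t|>1}\operatorname{arccosh}|t|\,dx\asymp|\eta|$.

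\begin{lemma}\label{adiab}\
\begin{enumerate}
\item $|\eta|+h\asymp\varphi(u(B))+h$.
\item If $h$ is small, $|N-1/h|\le1$ and $x\in\C$ satisfies $|x-x_*|\le100h$, then $\log\|B_N(x)\|\le\Gamma/h+C\log\frac1h$. If $x$ is also real, then $\log\|B_N(x)\|\ge\Gamma/h-C\log\frac1h$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $h$ is small, $\eta\ge0$ and $x_0=0$. Put $Q=t^2-1$, so that $X^2=QI$. Let $d(x)$ be the distance from $x$ to the complex zeros of $Q$. There are four zeros per period, of multiplicity at most two. By compactness in $\eta$, we have $|Q|\ge cd^2$ and $|Q'|\le C|Q|/d$ for $|\im x|\le1$. Hence
\begin{equation}\label{der}
(X\pm\sqrt Q)'=O(\sqrt{|Q|}/d),\qquad \big(\log(t\pm\sqrt Q)\big)'=O(1/d).
\end{equation}
Put $\epsilon(x)=h/d(x)$. Along $N$ consecutive steps, $\epsilon$ is below any fixed small constant except at $O(1)$ points. Its sum over the remaining points is $O(\log\frac1h)$.

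Let $n_\pm(x,v)=\|(X(x)\pm\sqrt{Q(x)})v\|$ and $\|v\|_x=(n_+^2+n_-^2)^{1/2}$. Then $n_++n_-\ge2\sqrt{|Q|}\,\|v\|$. Where $\epsilon$ is small, we get $ch\|v\|\le\|v\|_x\le C\|v\|$ and
\begin{equation}\label{npm}
n_\pm(x,B(x)v)=|t\pm\sqrt Q|\,n_\pm(x,v),\qquad|n_\pm(x',v)-n_\pm(x,v)|\le C\epsilon\|v\|_x
\end{equation}
for $|x'-x|\le h$. It follows that $\log\|B_N(x)\|\le\sum_{j<N}\log\mathrm{Spr}\,B(x+jh)+C\log\frac1h$. By \eqref{der} the sum is $\Gamma/h+O(\log\frac1h)$. This proves the upper bound in (2).

Let the \emph{core} be the set of $x\in[-\frac12,\frac12]$ with $t>1$ and $\sqrt Q\ge C_1\epsilon$, where $C_1$ is large. It is an interval, possibly empty, because $Q$ and $d$ decrease with $|x|$ on $\{t>1\}$. On the core, one step multiplies $n_-/n_+$ by at most $1-c\sqrt Q$. So by \eqref{npm} the cone $n_-\le n_+$ is preserved, and in this cone $n_+$ grows by a factor of at least $(1-C\epsilon)\mathrm{Spr}\,B$. Off the core, $\log\mathrm{Spr}\,B\le C\epsilon$. Hence the products before and after the core have norm at most $h^{-C}$. This proves the lower bound in (2).

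For (1), choose $\tilde B$ so that the translation number of $\tilde B(x)$ is $\pm\frac1\pi\arccos\min\{t,1\}$. The sign is constant, because the elliptic set is a single arc for $\eta>0$, and by continuity for $\eta=0$. We claim that the displacement over one turn is the sum of these numbers, up to $O(\log\frac1h)$.

Off the core, conjugate by the upper triangular matrix with positive diagonal that carries $\|\cdot\|_x$ to the Euclidean norm. By \eqref{npm}, each non-exceptional step becomes the rotation by its translation number, up to $O(\epsilon)$. On the core, a vector in the invariant cone never crosses the contracting eigendirection of $B(x)$. That direction turns by $O(1)$, since it is horizontal at most twice. This proves the claim.

Using \eqref{der} again, we obtain
\[
u(B)=U(\eta)+O\big(h\log\tfrac1h\big),\qquad U(\eta)=1-\frac2\pi\int_0^1\arccos\min\{t,1\}\,dx.
\]
Here $U(0)=0$, and $U'(\eta)=\frac2\pi\int_{t<1}(1-t^2)^{-1/2}dx\asymp\log(e/\eta)$ for $0<\eta\le1$. So $\varphi(U(\eta))\asymp\eta$ on $[0,\eta_0]$. Since $\varphi$ is increasing and doubling, and $\varphi(h\log\frac1h)\asymp h$, (1) follows.
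\end{proof}

\begin{lemma}\label{upper}
$\gamma(B)\le C(\varphi(u(B))+h)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{adiab} it suffices to show that $\gamma(B)\le C(|\eta|+h)$. We may assume that $|\eta|+h$ is small. Then $r_2^2-r_1^2\ge\frac12$, so $|B_{21}|\asymp1$. For any periodic function $\hat z$ with values in a compact subset of the hyperbolic upper half-plane,
\begin{equation}\label{hyp}
\gamma(B)\le\frac12\int_0^1\dist_{\rm hyp}\big(B(x)\hat z(x),\hat z(x+h)\big)\,dx .
\end{equation}
Put $s=|\sin\vartheta|$ and $s_0=C_2\sqrt{|\eta|+h}$, with $C_2$ large.

For $s\ge s_0/2$ we have $-Q\asymp s^2$. The fixed point $z=(X_{11}\pm i\sqrt{-Q})/B_{21}$ of $B(x)$ in the upper half-plane satisfies $\im z\asymp s$, $|z'|\le C$ and $|z''|\le C/s$. Its multiplier $\lambda=(t\pm i\sqrt{-Q})^{-2}$ satisfies $|\lambda-1|\asymp s$ and $|\lambda'|\le C$. On $\{s\ge s_0\}$ set
\[
\hat z=z+\frac{hz'}{\lambda-1}.
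\]
Both $B(x)\hat z(x)$ and $\hat z(x+h)$ equal $\hat z(x)+hz'(x)+O(h^2/s^2)$. The integrand in \eqref{hyp} is thus $O(h^2/s^3)$, and this region contributes $O(h^2/s_0^2)=O(h)$.

On $\{s<s_0\}$ set $\hat z=X_{11}/B_{21}+is_0$. Both fixed points of $B(x)$ lie within $Cs_0$ of $\hat z$, so $B\hat z-\hat z=O(s_0^2)$. The integrand is $O(s_0)$, and this region contributes $O(s_0^2)$. Finally, $x$ and $x+h$ lie in different regions on a set of measure $O(h)$, where the integrand is bounded.
\end{proof}

\subsection{Proof of Proposition~\ref{main}(1)}
Since $\gamma=0$ on $S$, we may assume that $E$ lies in a gap. Let $k=k(A_E)$. We first show that, for an absolute constant $K_1$,
\begin{equation}\label{tall}
\gamma(E)\ge K_1/q_n\quad\Longrightarrow\quad|k|<q_n/2 .
\end{equation}
Put $L=C_0+2$. We need two facts about an arbitrary level $l$.

\smallskip\noindent(a) \emph{If $\gamma(E)\ge\sigma_l\log\eta_0$, then $|k|\le C_0q_l$.}
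Indeed, a reduced matrix of level $l$ has label zero by \eqref{large}. So $k=w$, and Proposition~\ref{winding} applies.

\smallskip\noindent(b) \emph{If $h=h_l<\frac1{2L}$ and $\gamma(E)\ge K\sigma_{l+1}$, with $K$ a large absolute constant, then $|k|<q_{l+1}/2$.}

Let $B$ be a reduced matrix of level $l$, and let $B'$ be a reduced matrix obtained from $B$ by one more step. Then $\gamma(B')\ge K$, so the parameter $|\eta|$ of $B'$ is at least $ce^K$. Increase $|\eta|$ continuously, keeping the phase and $r_2$ fixed. The relation for $r_2^2$ in Lemma~\ref{normal} has a continuous non-increasing solution $m\ge0$. This gives a path of reduced, uniformly hyperbolic matrices with exponent at least $K/2$. We stop once the exponent exceeds $h^{-1}\log\eta_0$.

Apply Proposition~\ref{frames} to this path and the basis $(1/h,1)$. We obtain a piecewise continuous path of reduced, uniformly hyperbolic cocycles $B^{(s)}$ of frequency $h$, with $\gamma(B^{(s)})\ge Kh/2$. The label is constant on each piece. By \eqref{transf} and Proposition~\ref{frames}(1), it jumps by at most one between pieces. The final label is zero by \eqref{large}. The initial label is within one of $k(B)$, because $\pm B$ is the matrix of the inverse frame.

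Suppose that $|k(B)|\ge\frac1{2h}-L+1$. Then for some $s$,
\[
0<\tfrac1{2h}-L\le|k(B^{(s)})|\le\tfrac1{2h}-L+1 .
\]
This $B^{(s)}$ has $|\eta|\le\eta_0$ and $u(B^{(s)})\le2Lh$. Lemma~\ref{upper} gives $\gamma(B^{(s)})\le CLh$, a contradiction for large $K$. Therefore
\[
|k|\le\frac{|k(B)|}{\sigma_l}+C_0q_l<\frac1{2\sigma_{l+1}}-q_l<\frac{q_{l+1}}2 .
\]
This proves (b).

\smallskip
If $q_n\le2C_0$, then \eqref{tall} is vacuous for large $K_1$, since $\gamma\le\log8$ on $[-4,4]$. Otherwise let $l$ be the largest index with $2C_0q_l<q_n$. Then $q_{l+1}\le q_n\le2C_0q_{l+1}$. If $h_l<\frac1{2L}$, use (b). If not, then $q_l\asymp q_n$, and we use (a). This proves \eqref{tall}.

Now let $\N(E)\notin P_n$, and let $B$ be a reduced matrix of level $n$. By \eqref{tall}, $\gamma(B)\le2K_1$. If $|\eta|\ge\eta_0$, then $u(B)=1$. Otherwise Lemma~\ref{upper} applies. In both cases $\gamma(B)\le C(\varphi(u(B))+h_n)$. Proposition~\ref{winding} and $\gamma(E)=\sigma_n\gamma(B)$ complete the proof. \qed

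\subsection{Proof of Proposition~\ref{main}(2)}
Write $\sigma=\sigma_n$, $\tau=\sigma_{n+1}$, $h=h_n$ and $u=u_n(\xi)$. For large $K_0$, the hypothesis implies that $h$ is small and $\varphi(u)\ge cK_0h\log\frac1h$. Let $E$ range over a compact interval that $\N$ maps onto $I$. Take the frames of level $n$ given by Proposition~\ref{frames}.

If $|\eta|\ge\eta_0$ for some $E$, then $\gamma(E)\ge\sigma\ge cH_n(\xi)$ and we are done. Otherwise, Proposition~\ref{winding} and Lemma~\ref{adiab} give
\begin{equation}\label{Gam}
\Gamma\asymp|\eta|\asymp\varphi(u)\ge cK_0h\log\tfrac1h
\end{equation}
throughout. A change of frame alters the trace by $O(h)$, so $\eta$ has constant sign. Hence all the points $x_*$ lie, modulo $1$, in a fixed half-open interval $W$ of length $h$.

\smallskip\noindent\emph{Choice of the energy.}
Let $x_1,x_2,\ldots\in W$ be the successive returns of an orbit of the rotation by $h$, so that $x_{j+1}=x_j+N_jh-1$ with $|N_j-1/h|\le1$. Put
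\[
M_j=\Psi(\sigma x_{j+1})^{-1}A_E^{N_j\tau-\sigma}(\sigma x_j)\Psi(\sigma x_j)=\pm B_{N_j}(x_j).
\]
At each change of frame, keep $E$ fixed and insert a uniformly bounded homotopy from the identity to $R|_{\overline W}$. Now $\Psi|_{\sigma\overline W}$ and all $M_j$ depend continuously on one path parameter. By Lemma~\ref{adiab}, $\log\|M_j\|=\Gamma/h+O(\log\frac1h)>0$ along the path.

The product $M_p\cdots M_1$ is an iterate of $A_E$ of order $\pm p/\tau+o(p)$, multiplied by two matrices from a compact family. The number $\rho(A_E)$ changes by $|I|\ge3\tau$ along the path. So the displacement of the lifted product changes by at least $3p-o(p)$.

Write $M_j=\mathsf R(a_j)\Delta(\|M_j\|)\mathsf R(a_j')$, where $\mathsf R(a)$ is the rotation by $\pi a$ and the angles are continuous. A diagonal factor has displacement less than $\frac12$. Hence $\sum_{j<p}(a_j+a'_{j+1})$ changes by at least $2p-o(p)$. Some $a_j+a'_{j+1}$ therefore takes an integer value, and there $\|M_{j+1}M_j\|=\|M_{j+1}\|\|M_j\|$. Fix this $E$ and a corresponding reduced matrix $B$. With $N=\lfloor1/h\rfloor$,
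\[
\log\|B_{2N}(x_j)\|\ge2\Gamma/h-C\log\tfrac1h .
\]

\noindent\emph{Growth at this energy.}
We pass to a complex line, following an idea of Sorets and Spencer \cite{SS}. By Lemma~\ref{adiab}, $\log\|B_{2N}\|\le2\Gamma/h+C\log\frac1h$ on the disc $|x-x_j|\le50h$. Apply Cartan's minimum modulus theorem \cite[Lecture 11]{Le} to the entry that is largest at $x_j$. It gives $\log\|B_{2N}\|\ge2\Gamma/h-C\log\frac1h$ for $|x-x_j|\le5h$, outside discs of total diameter at most $h/2$. In particular, this holds on $W+iy$ for some $|y|\le h$.

The return matrices $M_j'$ along any orbit on this line satisfy
\[
\log\|M_j'\|=\Gamma/h+O(\log\tfrac1h),\qquad\|M'_{j+1}M'_j\|\ge h^C\|M'_{j+1}\|\|M_j'\|,
\]
with constants independent of $K_0$. We conclude as in the avalanche principle \cite{GS}. Write $M_j'=U_j\Delta(\|M_j'\|)V_j$ with $U_j,V_j$ unitary. For large $K_0$, \eqref{Gam} shows that $|(V_{j+1}U_j)_{11}|\ge h^C/2$. Then $\Delta(\|M'_{j+1}\|)V_{j+1}U_j$ preserves the cone $|v_2|\le\frac14h^C|v_1|$. In this cone it multiplies $|v_1|$ by at least $\frac14h^C\|M'_{j+1}\|$. Thus
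\[
\gamma(B(\cdot+iy))\ge\Gamma-Ch\log\tfrac1h .
\]
The left side is convex in $y$ and at most $2\pi|y|+C$, so it is $2\pi$-Lipschitz. Hence $\gamma(B)\ge\Gamma/2$, and $\gamma(E)=\sigma\gamma(B)\ge cH_n(\xi)$. \qed

\section{Lengths of spectral intervals}\label{S4}

By the Thouless formula, and since $\gamma=0$ on $S$, the function $\gamma$ is the Green function of $\C\setminus S$ and $d\N$ is the equilibrium measure. We use the Marchenko--Ostrovskii comb map; see \cite[Section 4]{EY}. The function
\[
\Theta(z)=1+\frac i\pi\int\log(z-E)\,d\N(E)
\]
is continuous on the closed upper half-plane and equals $\N+i\gamma/\pi$ on $\R$. It maps the open half-plane conformally onto the domain $\Omega$ obtained from the half-strip $(0,1)+i(0,\infty)$ by removing the vertical slits $\Theta(\text{gap})$.

Fix $z_*=iR$ with $R$ a large absolute constant, so that $\Theta(z_*)$ lies well above all slits. The harmonic measure of an interval $J$ at $z_*$ is at most $C|J|$. If $J\subset[-4,4]$, it is at least $c|J|$.

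\begin{lemma}\label{cover}
Let $I\subset[0,1]$ be an interval. Then $S\cap\N^{-1}(I)$ can be covered by at most $C$ intervals whose lengths are at most
\begin{enumerate}
\item $Cr$, if $|I|\le\min\{r,1/q_n\}$ and $H_n\le r$ on $I$;
\item $C\exp(-cq_{n+1}H_n(\xi))$, if $|I|\le1/q_{n+1}$ and $\xi\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Remove from $I$ its endpoints and its at most three points of $P_n$. Each removed point has at most two preimages in $S$. Let $J$ be the preimage of a remaining open interval. By Proposition~\ref{main}(1), $\Theta(J)$ lies in a half-disc of radius $Cr$ centred on $\R$. Brownian motion from $\Theta(z_*)$ reaches this half-disc before $\R$ with probability at most $Cr$. So $|J|\le Cr$.

(2) Put $\ell=q_{n+1}H_n(\xi)$. If $\ell\le C\log(2b_n)$, apply (1) at level $n+1$ with $r=2/q_{n+1}$. Otherwise, Proposition~\ref{main}(2) gives a wall of height at least $c\ell/q_{n+1}$ on each side of $I$, within distance $3/q_{n+1}$. The wall is a slit or a side of the half-strip. Split $I$ at the points of $P_{n+1}$ as before. Each resulting $\Theta(J)$ lies between the walls and below height $C/q_{n+1}$. To reach it, Brownian motion must cross a channel of width at most $7/q_{n+1}$ and length at least $c\ell/q_{n+1}$. This has probability at most $Ce^{-c\ell}$.
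\end{proof}

\begin{lemma}\label{length}
Let $J$ be a compact interval. Suppose that $\N(J)$ has midpoint $\xi$ and length $r\in[1/q_{n+1},1/q_n]$. Then $|J|\ge e^{-C\ell}$, where
\begin{equation}\label{ell}
\ell=\log\frac er+\frac{H_n(\xi)}r+\sum_{m<n}q_{m+1}H_m(\xi).
\end{equation}
\end{lemma}

\begin{proof}
Let $\varpi$ be the harmonic measure of $J$, transplanted to $\Omega$. It equals $1$ on the part of $\partial\Omega$ over the interior of $\N(J)$. By the maximum principle,
\begin{equation}\label{cos}
\varpi(\xi'+iy)\ge e^{-\pi y/r}\cos\big(\pi(\xi'-\xi)/r\big),\qquad|\xi'-\xi|<r/2 .
\end{equation}

Choose nested closed intervals $G_m\ni\xi$ bounded by neighbouring points of $P_m$. Then $|G_m|\ge\frac1{2q_m}$. By Proposition~\ref{main}(1), for a large $C_3$ the domain $\Omega$ contains
\[
\{\xi'+iy:\ \xi'\in\operatorname{int}G_m,\ y>C_3(H_m(\xi)+|\xi'-\xi|)\}.
\]
For $0<s\le1/q_m$ put $z_m(s)=\xi\pm s/8+2iC_3(H_m(\xi)+s)$, with the sign pointing to the farther endpoint of $G_m$. This point is at distance at least $cs$ from $\partial\Omega$.

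We apply Harnack's inequality $|\nabla\log\varpi|\le2/\dist(\cdot,\partial\Omega)$ along a path from $\Theta(z_*)$ to $z_n(r)$. Going to $z_0(1)$ changes $\log\varpi$ by $O(1)$. For each $m<n$, follow $z_m(s)$ from $s=1/q_m$ to $s=1/q_{m+1}$. This changes $\log\varpi$ by $O(\log b_m)$. Then move horizontally, and then vertically, to $z_{m+1}(1/q_{m+1})$. These two segments have length $O(H_m(\xi))$ and stay at distance at least $c/q_{m+1}$ from $\partial\Omega$. They change $\log\varpi$ by $O(q_{m+1}H_m(\xi))$. Finally, follow $z_n(s)$ to $s=r$ and use \eqref{cos}. We obtain $C|J|\ge\varpi(\Theta(z_*))\ge e^{-C\ell}$.
\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S5}

Constants may now depend on $D$. By \eqref{gauge}, for $\ell,R\ge1$ and $0<\delta\le1$,
\begin{equation}\label{doub}
f(\ell)\le CR^Cf(R\ell),\qquad\delta f(\ell)\le Cf(\ell+\log\tfrac1\delta),\qquad g_n(u/R)\le C_Rg_n(u).
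\end{equation}
Also, $g_n$ is decreasing and varies by a bounded factor on intervals of length $O(1/b_n)$. Monotonicity of the maps $\Phi_n$ gives the comparison principle
\begin{equation}\label{sub}
v_n'\le\Phi_n(v_{n+1}')\ \text{ for all }n\ge n_0\quad\Longrightarrow\quad v_n'\le v_n\ \text{ for all }n\ge n_0.
\end{equation}
The next lemma prevents constant factors from accumulating over the levels.

\begin{lemma}\label{gain}\
\begin{enumerate}
\item If $v\le g_n(1)$, then $\Phi_n(v)\ge\min\{v,cq_nf(\log eq_n)\}$.
\item If $v\ge g_n(1)$, $M\ge1$ and $K\ge K(M,D)$, then $\Phi_n(Kv)\le\frac KM\Phi_n(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), the expression in \eqref{Phi} is at least $c\delta q_nf(\log eq_n)+(1-\delta)v$.

For (2), let $\delta$ be a minimizer for $v$. If $\delta>\frac12$, then $\Phi_n(Kv)\le q_nf(\log eq_n)\le D\Phi_n(v)$. Otherwise test $\Phi_n(Kv)$ with $\delta/R$, which does not increase the first term. For $K\ge C_R$,
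\[
\int_{\delta/R}^{1/R}\min\{Kv,g_n\}\le\frac KR\int_\delta^1\min\{v,g_n\},\qquad
\int_{1/R}^1g_n\le C_Rg_n(1)\le2C_R\Phi_n(v).
\]
So $\Phi_n(Kv)\le(1+K/R+2C_R)\Phi_n(v)$. Take $R=2M$ and then $K$ large.
\end{proof}

The intervals $[j/q_n,(j+1)/q_n]\subset[0,1]$ will be called \emph{$n$-cells}. On each of them $u_n$ is uniformly distributed in $[0,1]$.

\subsection{The upper bound}
Put $\mathfrak c(I)=\HH^\omega_\infty(S\cap\N^{-1}(I))$. Let $c_n$ be the supremum of $\mathfrak c(I)/|I|$ over intervals $I\subset[0,1]$ with $|I|\ge1/q_n$. Clearly $c_n\le c_{n+1}<\infty$. We claim that
\begin{equation}\label{rec}
c_n\le C_4\Phi_n(c_{n+1}).
\end{equation}
An interval $I$ as above is covered by at most $3q_n|I|$ cells, so it is enough to estimate one $n$-cell.

In \eqref{Phi} we may replace any $\delta>\frac12$ by $1$, and any $\delta<\frac1{2b_n}$ by $0$, at the cost of a constant factor. If $\delta\ge\frac1{2b_n}$, Lemma~\ref{cover}(1) bounds $\mathfrak c$ of the central part $\{u_n\le\delta\}$ of the cell by $Cf(\log(eq_n/\delta))$. If $\delta\le\frac12$, divide the part $\{u_n\ge\delta\}$ into intervals $I'$ with $\frac1{4q_{n+1}}\le|I'|\le\frac1{q_{n+1}}$. By Lemma~\ref{cover}(2) and the definition of $c_{n+1}$,
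\[
\mathfrak c(I')\le C\int_{I'}\min\{c_{n+1},g_n(u_n(\xi))\}\,d\xi .
\]
Summing these bounds proves \eqref{rec}.

For a large constant $K$ we deduce that $c_n/K\le\Phi_n(c_{n+1}/K)$. If $c_{n+1}/K\ge g_n(1)$, this follows from Lemma~\ref{gain}(2) with $M=C_4$. Otherwise it follows from Lemma~\ref{gain}(1), because $c_n\le\min\{c_{n+1},C_4q_nf(\log eq_n)\}$. By \eqref{sub}, $c_n\le Kv_n$.

By Lemma~\ref{cover}(1), the part of $S$ over an $n$-cell is a union of at most $C$ sets of diameter at most $C/q_n$. On such sets $\HH^\omega_\epsilon=\HH^\omega_\infty$ once $n$ is large. Hence $\HH^\omega_\epsilon(S)\le Cc_n\le CV(\alpha,\omega)$ for every $\epsilon>0$.

\subsection{The lower bound}
Assume that $V(\alpha,\omega)>0$. Since $\Phi_n(v)>0$ for $v>0$, all $v_n$ are positive. Put $\hat v_n=v_n/K$, with $K=K(D)$ large, and fix $n_0$ with $q_{n_0}\ge4$.

\subsubsection{Construction of a measure}
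We construct measures $\mu_n$ on $[0,1]$, for $n\ge n_0$, each of mass $\hat v_{n_0}$. The measure $\mu_n$ is carried by non-overlapping intervals of length at least $4/q_n$, called \emph{blocks}. Its density $\mu_n'$ is constant on each block and at most $\hat v_n$. We start with $\mu_{n_0}=\hat v_{n_0}d\xi$.

If $\hat v_{n+1}<g_n(1)$, let $\mu_{n+1}=\mu_n$ and $\delta_n=1$.

Otherwise call $n$ \emph{active}. Then $\Phi_n(\hat v_{n+1})\ge4\hat v_n$ by Lemma~\ref{gain}(2). For $v=\hat v_{n+1}$, the two terms in \eqref{Phi} are equal at some $\delta^*\in(0,1)$, and each is then at least $2\hat v_n$. Put
\[
\delta_n=\min\{\delta^*,\tfrac12\},\qquad\varrho=\mathbf 1_{[\delta_n,1]}\min\{\hat v_{n+1},g_n\},\qquad\text{so that}\quad\int_0^1\varrho\ge2\hat v_n.
\]
The $n$-cells contained in a block fill at least half of it. Map the block affinely onto their union, which at most doubles the density. In each cell, redistribute the mass proportionally to $\varrho(u_n(\xi))$. The density is now at most $\varrho(u_n(\xi))$. Finally, divide each cell into equal blocks with lengths in $[4/q_{n+1},8/q_{n+1}]$, and average the density over each block. This defines $\mu_{n+1}$.

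The last step needs $b_n\ge4$. To check this, note that $g_n(0)\ge v_{n+1}=K\hat v_{n+1}$. So $g_n(u_*)=\hat v_{n+1}$ for some $u_*\in(0,1]$, and $f(1+b_nu_*)\le f(1)/K$. By \eqref{doub}, $b_nu_*$ is as large as we wish when $K$ is large. Moreover, $\varrho$ is doubling on $[\delta_n,1]$ and constant on $[\delta_n,u_*]$ if $u_*>\delta_n$. Hence
\[
\sup\varrho\le\frac{C}{\max\{\delta_n,u_*\}}\int_0^1\varrho .
\]
In particular, $\mu_{n+1}'\le C\mu_n'/u_*\le\frac12b_n\mu_n'$ at active levels. Since $b_nb_{n+1}\ge2$, we have pointwise, for $n\ge m\ge n_0$,
\begin{equation}\label{decay}
\mu_n'/q_n\le C2^{-(n-m)/2}\mu_m'/q_m .
\end{equation}
At every level, active or not,
\begin{equation}\label{dens}
\mu'_{n+1}\le Cg_n\circ u_n,\qquad\mu'_{n+1}\le\frac{C\hat v_n}{\delta_n},\qquad\hat v_n\le Cq_nf\Big(\log\frac{eq_n}{\delta_n}\Big).
\end{equation}

Step $n$ moves mass by at most $2/q_n$, and $\sum_{m\ge n}2/q_m\le8/q_n$. So $\mu_n$ converges weakly to a measure $\mu$. For every interval $I$, $\mu(I)$ is at most the $\mu_n$-measure of the closed $8/q_n$-neighbourhood of $I$.

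\subsubsection{Mass of an interval}
Let $I$ have midpoint $\xi$ and length $r\in[1/q_{n+1},1/q_n]$, with $n\ge n_0$. We bound $\mu(I)$ in terms of each summand in \eqref{ell}.

First, comparison with $\mu_n$ and $\mu_{n+1}$ gives, by \eqref{dens} and \eqref{doub},
\[
\mu(I)\le C\min\Big\{1,\frac{rq_n}{\delta_n}\Big\}f\Big(\log\frac{eq_n}{\delta_n}\Big)\le Cf\Big(\log\frac er\Big).
\]
In particular, $\mu$ has no atoms.

Second, suppose that $H_n(\xi)\ge100r$. Then $H_n\asymp H_n(\xi)$ on the $8/q_{n+1}$-neighbourhood of $I$. Since $\ell f(\ell)$ is non-increasing, \eqref{dens} gives
\[
\mu(I)\le Crq_{n+1}f(q_{n+1}H_n(\xi))\le Cf(H_n(\xi)/r).
\]

Third, let $n_0\le m<n$. Then $H_m\asymp H_m(\xi)$ on the $8/q_n$-neighbourhood of $I$. By \eqref{decay} and \eqref{dens},
\[
\mu(I)\le C2^{-(n-m)/2}f(q_{m+1}H_m(\xi)).
\]

For small $r$, the terms of \eqref{ell} with $m<n_0$ add up to at most $\log(e/r)$. So at least one of the following holds: $\log(e/r)\ge c\ell$; or $H_n(\xi)/r\ge\max\{100,c\ell\}$; or $q_{m+1}H_m(\xi)\ge c\ell/(n-m)^2$ for some $n_0\le m<n$. In each case \eqref{doub} gives $\mu(I)\le Cf(\ell)$, with $C$ independent of $n_0$.

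By Lemma~\ref{length} and the continuity of $\N$, it follows that $\mu(\N(J))\le C\omega(|J|)$ for all sufficiently short intervals $J$. Since $\N(S)=[0,1]$, we get $\HH^\omega(S)\ge c\hat v_{n_0}$. Letting $n_0\to\infty$ completes the proof of Theorem~\ref{T1}. \qed

\section{Proof of Theorems~\ref{T2} and~\ref{T3}}\label{S6}

Constants may now depend on $\alpha$ and $t$. The first term in \eqref{Phi} increases with $\delta$ and the second decreases. So for every $\delta$, $\Phi_n(v)$ lies between the smaller of the two terms and their sum.

\subsection{Proof of Theorem~\ref{T2}}
Let $\omega=\widehat\omega_t$, and consider large $n$ with $\log b_n\ge cq_n$. Take $\delta=e^{-L}$ with $\log q_n\le L=o(q_n)$. On $[\delta,1]$,
\[
g_n(u)\asymp\frac{q_n}{\varphi(u)\log^tb_n}\le e^{o(q_n)},\qquad\text{and}\qquad\int_\delta^1\frac{du}{\varphi(u)}=L+\frac{L^2}2 .
\]
For $v\ge g_n(\delta)$, the two terms in \eqref{Phi} are therefore comparable to
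\begin{equation}\label{two}
\frac{q_n}{L\log^tL}\qquad\text{and}\qquad\frac{q_nL^2}{\log^tb_n}.
\end{equation}

(1) If $\beta(\alpha)>0$, there are infinitely many such $n$. Take $t=3$ and $L=q_n/\log q_n$. Both terms in \eqref{two} are $O(\log^{-2}q_n)$. So $v_n\le\Phi_n(\infty)\to0$ along a subsequence, and $V=0$.

(2) We may assume that $1\le t<3$. Put $\epsilon=(3-t)/3$ and $L=q_n^{1-\epsilon}$. Both terms in \eqref{two} are at least $q_n^{\epsilon-o(1)}$. Let $v_n'=q_n^{\epsilon/2}$. For all large $n$ we have $v'_{n+1}\ge e^{cq_n}\ge g_n(\delta)$, and hence $v_n'\le\Phi_n(v'_{n+1})$. By \eqref{sub}, $V=\infty$. \qed

\subsection{Proof of Theorem~\ref{T3}}
Let $\omega=\omega_t$ with $t>1$, and put $L_n=\log(eb_n)$. Suppose that $V>0$, and put $N_n=q_n/v_n\ge1$. Substitute $u=j/b_n$ in \eqref{Phi} and use $1+b_n\varphi(j/b_n)\ge j/L_n$. For every $\delta$ we get
\[
\frac1{N_n}\le\Big(\log\frac{eq_n}\delta\Big)^{-t}+\int_{\delta b_n}^\infty\min\Big\{\frac1{N_{n+1}},\frac{L_n^t}{j^t}\Big\}\,dj .
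\]
The choices $\delta=b_n^{-1/2}$ and $\delta=0$ give, respectively,
\[
L_n^t\le CN_n,\qquad N_{n+1}\le C(N_nL_n)^{t/(t-1)} .
\]
Since $N_n\le q_n/v_0$, the first inequality gives $\log q_{n+1}\le Cq_n^{1/t}$. This proves (1).

Together, the two inequalities give $N_{n+1}\le CN_n^{(t+1)/(t-1)}$. Hence $\log N_n$, $\log L_n$ and $\log\log q_n$ are all $O\big((\frac{t+1}{t-1})^n\big)$. So $\Upsilon\le\frac{t+1}{t-1}$, which is the upper bound in (2).

Finally, suppose that $\log\log q_{n+1}/\log\log q_n\to\Upsilon\in(1,\infty)$, and let $1<t<\frac{\Upsilon+1}{\Upsilon-1}$. Then $L_n\sim\log q_{n+1}$ and $L_{n+1}=L_n^{\Upsilon+o(1)}$. Choose $p>t$ so close to $t$ that
\[
1-p\Upsilon(1-1/t)>-p,
\]
and put $v_n'=q_nL_n^{-p}$. Take $\delta=1/b_n$ with $n$ large. The first term in \eqref{Phi} exceeds $v_n'$. For $1\le j\le\frac14L_nL_{n+1}^{p/t}$ we have $j\le\sqrt{b_n}$, so
\[
1+b_n\varphi(j/b_n)\le1+2j/L_n\le L_{n+1}^{p/t},
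\]
that is, $g_n(j/b_n)\ge v'_{n+1}$. With $v=v'_{n+1}$, the second term is thus at least $cq_nL_nL_{n+1}^{-p(1-1/t)}\ge v_n'$. By \eqref{sub}, $V=\infty$. This proves the equality in (2). \qed

\begin{thebibliography}{99}
\bibitem{AK} A. Avila, R. Krikorian, \emph{Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. 164 (2006).
\bibitem{ALSZ} A. Avila, Y. Last, M. Shamis, Q. Zhou, \emph{On the abominable properties of the almost Mathieu operator with well-approximated frequencies}, Duke Math. J. 173 (2024), 603--672; arXiv:2110.07974.
\bibitem{BJK1} S. Becker, S. Jitomirskaya, I. Krasovsky, \emph{Critical almost Mathieu operator: hidden singularity, gap continuity, and the Hausdorff dimension of the spectrum}, arXiv:1909.04429.
\bibitem{BJK2} S. Becker, S. Jitomirskaya, I. Krasovsky, \emph{Hidden singularity and fractal dimensions for extended Harper operators}, arXiv:2610.35822.
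\bibitem{BJ} J. Bourgain, S. Jitomirskaya, \emph{Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential}, J. Stat. Phys. 108 (2002).
\bibitem{BF} V. Buslaev, A. Fedotov, \emph{On the difference equations with periodic coefficients}, Adv. Theor. Math. Phys. 5 (2001); arXiv:math-ph/0206020.
\bibitem{CS} W. Craig, B. Simon, \emph{Subharmonicity of the Lyaponov index}, Duke Math. J. 50 (1983), 551--560.
\bibitem{DF} D. Damanik, J. Fillman, \emph{One-dimensional ergodic Schr\"odinger operators I, II}, Amer. Math. Soc., 2022, 2024.
\bibitem{EY} A. Eremenko, P. Yuditskii, \emph{Comb functions}, Contemp. Math. 578 (2012); arXiv:1109.1464.
\bibitem{GS} M. Goldstein, W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).
\bibitem{HLQZ} B. Helffer, Q. Liu, Y. Qu, Q. Zhou, \emph{Positive Hausdorff dimensional spectrum for the critical almost Mathieu operator}, arXiv:1804.01658.
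\bibitem{HS} B. Helffer, J. Sj\"ostrand, \emph{Semi-classical analysis for Harper's equation III}, M\'em. Soc. Math. France 39 (1989).
\bibitem{La} Y. Last, \emph{Zero measure spectrum for the almost Mathieu operator}, Comm. Math. Phys. 164 (1994), 421--432.
\bibitem{LS} Y. Last, M. Shamis, \emph{Zero Hausdorff dimension spectrum for the almost Mathieu operator}, arXiv:1510.07651.
\bibitem{Le} B. Ya. Levin, \emph{Lectures on entire functions}, Amer. Math. Soc., 1996.
\bibitem{QW} Y. Qu, P. Wang, \emph{Almost sure lower bound for the Hausdorff dimension of the spectrum of critical AMO}, arXiv:2611.33930.
\bibitem{SS} E. Sorets, T. Spencer, \emph{Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials}, Comm. Math. Phys. 142 (1991).
\end{thebibliography}
\end{document}
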